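# Karper's scheme for the three-dimensional compressible Navier–Stokes equations converges for every γ > 5/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convergence of a numerical scheme to a weak solution of the time-dependent three-dimensional isentropic Navier–Stokes equations has been known only for adiabatic exponents $\gamma>3$. We prove that Karper's finite element–finite volume scheme converges for every $\gamma>5/4$ and all finite-energy data. This includes the physical values $5/3$, $7/5$ and $4/3$. No artificial pressure is added, and no bound on the numerical solution is assumed.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain and $Q=(0,T)\times\Omega$. We consider
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}S,\qquad u|_{\partial\Omega}=0 .
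$$
Here $p=a\rho^\gamma$ and $S=\mu\nabla u+(\mu+\lambda)(\operatorname{div}u)I$, with $a,\mu>0$ and $\mu+\lambda\ge0$. Put $\nu=2\mu+\lambda$ and $P=p/(\gamma-1)$. The data $\rho_0\geq 0$, $m_0$ have finite energy $\mathcal E_0=\int(|m_0|^2/(2\rho_0)+P(\rho_0))$.

A *weak solution* is a pair $0\le\rho\in L^\infty(0,T;L^\gamma)$, $u\in L^2(0,T;H^1_0)$ with the following properties.

* The momentum equation holds, with datum $m_0$, against $C_c^\infty([0,T)\times\Omega)$.
* After extension by zero, the equation
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0\tag{1}$$
holds, with datum $b(\rho_0)$, against $C_c^\infty([0,T)\times\mathbb R^3)$. Here $b$ is the identity or any function in $C^1[0,\infty)$ with compactly supported derivative.
* For a.e. $t$, $\ \int(\frac12\rho|u|^2+P(\rho))(t)+\int_0^t\!\int S:\nabla u\le\mathcal E_0$.

### 1.1. Previous results

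Karper [15] constructed a scheme that converges to a weak solution when $\gamma>3$; see also [5]. For smaller $\gamma$ the known results are of other kinds:

* convergence to dissipative measure-valued solutions, and to a strong solution while one exists [6, 7, 16];
* error estimates relative to a smooth solution [10];
* convergence for the stationary equations with $\gamma>3/2$ [19];
* for heat-conducting fluids, convergence to weak solutions assuming uniformly bounded numerical solutions [8].

Kwon and Novotný [16] single out convergence to a weak solution below $\gamma=3$ as an open problem, and describe the range below $3/2$ as unreachable at the time.

Existence of weak solutions is due to Lions [17] for $\gamma\ge9/5$, and to Feireisl, Novotný and Petzeltová [9] for $\gamma>3/2$. In recent preprints, Hong, Peng and Zhu [13] reach $\gamma>4/3$ on the torus and state an extension to smooth bounded domains, and Liu and Zhang [18] reach $\gamma>9/8$ on $\mathbb R^3$. Their final limits are taken along exact solutions of a system with artificial pressure. They do not treat discretizations.

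### 1.2. The scheme

Take conforming tetrahedral meshes of polyhedral sets $\Omega_h\subset\overline\Omega$ such that each compact subset of $\Omega$ lies in $\Omega_h$ for small $h$. Each cell has diameter at most $h$ and contains a ball of radius $c_0h$. The time step satisfies $c_0h\le\tau\le h/c_0$ and $T/\tau\in\mathbb N$.

The density $\rho^n$ is piecewise constant. The velocity $u^n$ lies in the Crouzeix–Raviart space $V_h$: it is piecewise affine, and its face means $u_\sigma$ are single-valued and vanish on $\partial\Omega_h$. A hat denotes cell averages, and $\nabla_h$ is the cellwise gradient. Put
$$v=\hat u,\qquad m=\rho v,\qquad S_h=\mu\nabla_hu+(\mu+\lambda)(\operatorname{div}_hu)I .$$

Let $\sigma$ be a face of a cell $K$, with outer normal $\mathbf n$ and neighbouring cell $K'$. Set
$$w=u_\sigma\cdot \mathbf n,\qquad w^-=\max(-w,0),\qquad [r]=r_{K'}-r_K,\qquad \{r\}=\tfrac12(r_K+r_{K'}).$$
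On boundary faces all jumps are set to zero. With $d=h^{1-\epsilon}$, the stabilized upwind fluxes are
$$F(r)=r_Kw-(w^-+d)[r],\qquad G=m_Kw-w^-[m]-d[\rho]\{v\}.$$
Both change sign when $K$ and $K'$ are exchanged.

Write $(\operatorname{Div}J)_K=|K|^{-1}\sum_{\sigma\subset\partial K}|\sigma|J_{K\sigma}$. Let $r^\circ$ be the value at the previous time level, and $D_tr=(r-r^\circ)/\tau$. Karper's scheme is
$$D_t\rho+\operatorname{Div}F(\rho)=0,\tag{2}$$
$$\int(D_tm+\operatorname{Div}G)\cdot\hat\phi+\int(S_h-p(\rho)I):\nabla_h\phi=0\qquad(\phi\in V_h).\tag{3}$$

Let $\mathcal E_h^n=\int(\frac12\rho^n|v^n|^2+P(\rho^n))$, where $v^0=m^0/\rho^0$. We assume that the piecewise constant initial data satisfy $\rho^0>0$, $\rho^0\to\rho_0$ in $L^\gamma$, $m^0\to m_0$ in $L^1$, and $\limsup\mathcal E_h^0\le\mathcal E_0$. By Jensen's inequality, $\rho^0=\hat\rho_0+h$ and $m^0=\hat m_0$ will do. The numerical solution $(\rho_h,u_h)$ equals $(\rho^n,u^n)$ on $((n-1)\tau,n\tau]$ and is extended by zero outside $\Omega_h$.

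### 1.3. The new result

**Theorem 1.** *Let $\gamma>5/4$ and $\epsilon_*(\gamma)<\epsilon<2$, where*
$$\epsilon_*(\gamma)=0\quad(\gamma\ge3/2),\qquad \epsilon_*(\gamma)=\frac{16(3-2\gamma)}{3(7-4\gamma)}\quad(5/4<\gamma\le3/2).$$
*The scheme (2)–(3) is solvable. Every sequence of its solutions with $h\to0$ has a subsequence such that*
$$\rho_h\to\rho,\quad m_h\to\rho u\ \text{ in }L^1(Q),\qquad \rho_h\to\rho\ \text{ in }L^\gamma_{\rm loc}(Q),\qquad (u_h,\nabla_hu_h)\rightharpoonup(u,\nabla u)\ \text{ in }L^2(Q),$$
*where $(\rho,u)$ is a weak solution with data $(\rho_0,m_0)$.*

Karper required $\gamma>3$ and $\epsilon>1/6$. Here $\epsilon=1$, which gives first-order artificial diffusion, is admissible for $\gamma>27/20$, and hence for air. The choice $\epsilon=4/3$ is admissible for all $\gamma>5/4$.

As a corollary, no-slip weak solutions exist in every bounded Lipschitz domain for $\gamma>5/4$. This extends the range stated for bounded domains in [13]. We do not improve the whole-space existence threshold of [18], and we make no claim for $\gamma\le5/4$.

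### 1.4. Method

In their one-dimensional finite element analysis, Jenssen and Karper [14] obtain compactness of the specific volume from the discrete effective viscous flux and convexity. Following Kazhikhov and Shelukhin, they control the specific volume through a *bounded* discrete potential $\omega^h$ whose time derivative is that flux.

We use the three-dimensional analogue $\omega_h=\Delta^{-1}\operatorname{div}m_h$, suitably localized. The difficulty is that a nonlinear function of the numerical density carries a dissipation term bounded only in $L^1$, while $\omega_h$ is no longer bounded. We restore boundedness by truncating $\omega_h$, in the manner of [1]; compare also [2]. This proves the theorem for $\gamma>3/2$.

For $\gamma\le3/2$ we also need a density estimate. We combine Serre's space-time Monge–Ampère test [20] with a cap on the Hessian, a device introduced in this context in [13] and based on barycentric transport [12]. We make the determinant large only on a small set. This keeps the viscous cost independent of the cap and raises the gain of integrability from the $1/6$ of [13] to $1/4$. The argument uses no particle trajectories, so it tolerates discretization errors.

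## 2. Stability

Put $\beta=2-\epsilon$ and $\kappa=hd=h^\beta$. The hypothesis says that $0<\beta<2$ and
$$\beta<\beta_*:=\frac{2(4\gamma-3)}{3(7-4\gamma)}\qquad\text{if }\gamma\le3/2.\tag{4}$$

We embed $\overline\Omega$ in a large torus $\mathbb T^3$, and drop the index $h$ until limits are taken. We use these conventions.

* $\|\cdot\|_s$ is the norm of $L^s((0,T)\times\mathbb T^3)$.
* $\|\cdot\|_s'$ is the norm of $L^s((0,T)\times\Omega')$, for an arbitrary $\Omega'\Subset\Omega$. Local estimates hold for small $h$, with constants depending on $\Omega'$.
* In norms, a face quantity $f_{K\sigma}$ stands for the function equal to $\max_\sigma|f_{K\sigma}|$ on $K$.
* $\tilde r$ is the continuous, piecewise affine interpolant in time of $(r^n)$.

We use inverse inequalities and the following standard finite element estimates (see [5, 15]). For $u\in V_h$, we have $|u-v|\le Ch|\nabla_hu|$ and
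$$\|u\|_{L^6}+\frac{\|u(\cdot+\xi)-u\|_{L^2}}{|\xi|+h}+\frac{\|\nabla u-\nabla_hu\|_{H^{-1}}}{h}\le C\|\nabla_hu\|_{L^2}.\tag{5}$$
Here $\nabla u$ is the distributional gradient. The last bound holds because the jumps of $u$ have mean zero. For piecewise constant $r$ and small $|\xi|$,
$$\|r\|_{L^6(\Omega')}+\frac{\|r(\cdot+\xi)-r\|_{L^2(\Omega')}}{|\xi|+h}\le C\big(\|r\|_{L^2}+h^{-1}\|[r]\|_{L^2}\big).\tag{6}$$

Let $B\in C[0,\infty)\cap C^2(0,\infty)$ with $B(0)=0$, and put $B(x|y)=B(x)-B(y)-B'(y)(x-y)$. Multiplying (2) by $B'(\rho)$ gives
$$D_tB(\rho)+\operatorname{Div}F(B(\rho))=(B-\rho B')\operatorname{div}_hu-\mathcal N_B,\tag{7}$$
where
$$\mathcal N_B|_K=\frac{B(\rho_K^\circ|\rho_K)}{\tau}+\sum_{\sigma\text{ interior}}\frac{|\sigma|}{|K|}(w^-+d)B(\rho_{K'}|\rho_K).$$
The term $\mathcal N_B$ is linear in $B$, and nonnegative when $B$ is convex.

Put $\gamma_0=\min(\gamma,2)$ and, for $k\ge1$,
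$$T_k(\rho)=\frac{k\rho}{k+\rho},\qquad L_k(\rho)=\rho\log\frac{\rho}{k+\rho}.$$
These functions are bounded, and
$$\rho L_k'-L_k=T_k,\qquad L_k''=\frac{k^2}{\rho(k+\rho)^2},\qquad T_k-\rho T_k'=\frac{T_k^2}{k}.$$

**Lemma 2.** *The scheme is solvable, and every solution has $\rho>0$ on $\Omega_h$. With $\rho^{\rm up}$ the upwind density,*
$$\mathcal E_h^n+\int_0^{n\tau}\!\!\int S_h:\nabla_hu\le\mathcal E_h^0,\tag{8}$$
$$\|\sqrt\rho-\sqrt{\rho^\circ}\|_2+\|\sqrt{\rho^\circ}(v-v^\circ)\|_2+\|\sqrt{|w|}\,[\sqrt\rho]\|_2+\|\sqrt{\rho^{\rm up}|w|}\,[v]\|_2\le C\sqrt h,\tag{9}$$
$$\|d[\sqrt\rho]\|_2+\|d[\rho^{\gamma/2}]\|_2\le C\sqrt\kappa,\qquad \|\mathcal N_{T_k}\|_1\le Ck^{1-\gamma_0}.\tag{10}$$

*Proof.* For given $u$, equation (2) multiplied by $|K|$ is a linear system with nonpositive off-diagonal entries and positive column sums. It therefore has a unique solution $\rho(u)$, which is positive and continuous in $u$.

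Note that $G=\{v\}F(\rho)-\frac12\rho^{\rm up}|w|[v]$. Using (2), and (7) with $B=P$, the left side of (3) at $\phi=u$ equals
$$D_t\mathcal E_h+\int\Big(S_h:\nabla_hu+\mathcal N_P+\frac{\rho^\circ|v-v^\circ|^2}{2\tau}\Big)+\frac12\sum_\sigma|\sigma|\rho^{\rm up}|w||[v]|^2.$$
This is at least $\mu\|\nabla_hu\|_{L^2}^2-\mathcal E_h^\circ/\tau$, so Brouwer's theorem gives a solution. Summing in time gives (8), the second and fourth bounds in (9), and $\|\mathcal N_P\|_1\le C$.

Integrating (7) with $B=L_1$ gives $\|\mathcal N_{L_1}\|_1\le C$. Moreover,
$$(P+L_1)''\ge c(\rho^{-1}+\rho^{\gamma_0-2}),\qquad |T_k''|\le 2k^{1-\gamma_0}\rho^{\gamma_0-2}.$$
The remaining bounds now follow from
$$x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2,\qquad P(x|y)+P(y|x)\ge c(x^{\gamma/2}-y^{\gamma/2})^2.\qquad\square$$

In particular $u$, $v$, $w$ and $h\nabla_hu$ are bounded in $L^2L^6$, and $\|[v]\|_2\le Ch$.

By (6) and (10), $\int_0^T\|\rho^{\gamma/2}\|_{L^6(\Omega')}^2\,dt\le C/\kappa$. An inverse inequality and interpolation with $L^\infty L^\gamma$ give
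$$\int_0^T\|\rho\|_{L^\infty(\Omega')}^\gamma\le\frac C{h\kappa},\qquad \int_0^T\|\rho\|_{L^{2\gamma}(\Omega')}^{4\gamma/3}+\int_0^T\!\!\int_{\Omega'}\rho^{5\gamma/3}\le\frac C\kappa.\tag{11}$$
Consequently
$$\|\rho\|_2'\le C\min(\kappa^{-1/2},h^{-1/2}).\tag{12}$$
This is clear for $\gamma\ge2$. For $\gamma<2$, interpolation gives $(\|\rho\|'_2)^2\le C\kappa^{-\vartheta}$ with $\vartheta=3(2-\gamma)/(2\gamma)<1$, so it suffices to check $\beta\vartheta\le1$. If $\gamma\ge3/2$, then $\vartheta\le1/2$. If $\gamma\le3/2$, then $\beta_*\vartheta=\frac{(4\gamma-3)(2-\gamma)}{\gamma(7-4\gamma)}\le1$.

## 3. Consistency

**Lemma 3.** *For $r=B(\rho)$ there is a field $e_r$ such that, in $(0,T)\times\mathbb T^3$,*
$$\partial_t\tilde r+\operatorname{div}(rv+e_r)=(B-\rho B')\operatorname{div}_hu-\mathcal N_B,\qquad |e_r|\le C\big(h|r||\nabla_hu|+(|w|+d)|[r]|\big).\tag{13}$$
*There is a matrix field $e_m$ such that, in the interior of $(0,T)\times\Omega_h$,*
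$$\partial_t\tilde m+\operatorname{div}\Sigma=0,\qquad \Sigma=m\otimes v+pI-S_h+e_m,\tag{14}$$
$$|e_m|\le C\big(|m-m^\circ|+h|m||\nabla_hu|+|w||[m]|+d|[\rho]||\{v\}|\big).$$

*Proof.* Let $\phi$ be smooth, with face means $\phi_\sigma$. Let $\phi_K$ be either its cell mean or $\frac14\sum_{\sigma\subset\partial K}\phi_\sigma$. For an antisymmetric flux $J$ that vanishes on boundary faces, the divergence theorem gives
$$\sum_K|K|(\operatorname{Div}J)_K\phi_K+\int rv\cdot\nabla\phi=\sum_K\sum_\sigma|\sigma|(J_{K\sigma}-r_Kv_K\cdot \mathbf n)(\phi_K-\phi_\sigma).$$
By scaling, $|\phi_K-\phi_\sigma|\le Ch^{-2}\|\nabla\phi\|_{L^1(K)}$. By the Hahn–Banach theorem, the contribution of $K$ equals $-\int_Ke\cdot\nabla\phi$ for a field with $|e|\le C\max_\sigma|J_{K\sigma}-r_Kv_K\cdot \mathbf n|$. Applied to (7) with cell means, this gives (13).

In (3), use the element of $V_h$ with face means $\phi_\sigma$. Its gradient is the cell mean of $\nabla\phi$, so the stress terms are exact. Its cell mean is $\frac14\sum_\sigma\phi_\sigma$. Since $\tau\ge c_0h$, replacing it by $\phi$ in the time derivative costs at most $C|m-m^\circ|\,\|\nabla\phi\|_{L^1(K)}$. The same argument now gives (14). $\square$

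**Lemma 4.** *We have $\|e_\rho\|_1\to0$ and*
$$\|\rho-\rho^\circ\|_1+\|m-m^\circ\|_1+\|(\rho-\rho^\circ)_+v\|_1+\|w[\rho]\|_1+\|h\rho\nabla_hu\|_1'\le C\sqrt h,\tag{15}$$
$$\|e_m\|_1'\le C\zeta_h,\qquad \zeta_h:=h^{1/4}+\sqrt\kappa+h(h\kappa)^{-1/(2\gamma)}.\tag{16}$$
*If $\gamma\le2$, then also $\|d[\rho]\|_\gamma\le C\sqrt\kappa$.*

*Proof.* For two states with $\rho_1\ge\rho_2$,
$$(\rho_1-\rho_2)|v_1|\le2(\sqrt{\rho_1}-\sqrt{\rho_2})\sqrt{\rho_1}|v_1|,\qquad m_1-m_2=(\rho_1-\rho_2)v_1+\rho_2(v_1-v_2).\tag{17}$$
Also $\|(\rho_K+\rho_{K'})w\|_1\le C$, because $\gamma>6/5$. The first four terms of (15) are therefore bounded by (9) and Cauchy–Schwarz. The fifth is bounded by (12).

For (16), we use (9)–(12), (17) and $\|w\|_{L^2L^\infty}\le Ch^{-1/2}$:
$$
\begin{aligned}
\|w[m]\|_1&\le C\sqrt h\,\|w\|_{L^1L^\infty}^{1/2}+C\sqrt h\le Ch^{1/4},\\
\|h|m|\nabla_hu\|_1'&\le Ch\Big(\int_0^T\|\rho\|_{L^\infty(\Omega')}\Big)^{1/2}\le Ch(h\kappa)^{-1/(2\gamma)},\\
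\|d[\rho]\{v\}\|_1'&\le C\|d[\sqrt\rho]\|_2+d\|[\rho]\|_2'\|[v]\|_2\le C\sqrt\kappa .
\end{aligned}
$$

Globally, $\|h\rho\nabla_hu\|_1\le C\|h\nabla_hu\|_{L^2L^5}\le Ch^{1/10}$ and $\|d[\rho]\|_1\le C\sqrt\kappa$. Hence $\|e_\rho\|_1\to0$. The last claim follows from $|[\rho]|\le C|[\rho^{\gamma/2}]|(\rho_K+\rho_{K'})^{1-\gamma/2}$ and Hölder's inequality. $\square$

## 4. Integrability of the density beyond 3/2

In this section $\mathbb T^4$ is a fixed torus containing $\overline Q$, and $D=(\partial_t,\nabla)$.

**Lemma 5.** *Let $f\geq0$ be bounded, with mean $1$ on $\mathbb T^4$, and let $\Lambda>I$ be a diagonal matrix. There is $\theta\in C^{1,1}(\mathbb T^4)$ such that $H=I+D^2\theta$ satisfies $0\le H\le\Lambda$ and, at almost every point, at least one of the following:*

(a) $\det H\ge f$;

(b) *$H\ge\xi\otimes\xi$ for some $\xi$ with $\Lambda^{-1}\xi\cdot\xi=1$.*

*Proof.* We adapt Gangbo's variational argument [11]. Put $N=I-\Lambda^{-1}$. For continuous periodic $g$ define
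$$\phi_g(z')=\max_y\big(z'\cdot y-\tfrac12Ny\cdot y-g(y)\big),\qquad \psi_g(z)=\min_{z'}\big(\phi_g(z')+\tfrac12\Lambda(z-z')\cdot(z-z')\big).$$
The convex envelope of $\frac12Ny\cdot y+g$ has the form $\frac12Ny\cdot y+g_1$, with $g_1\le g$ periodic. The Legendre transform of $\psi_g$ is $\frac12|y|^2+g_1$. Hence $\theta_g=\psi_g-\frac12|z|^2$ is periodic.

Consider $\mathcal J(g)=\int_{\mathbb T^4}(f\theta_g+g)$. It is continuous in the uniform norm and unchanged by adding constants to $g$. Also $\mathcal J(g_1)\le\mathcal J(g)$. The functions $g_1$ are periodic and uniformly semiconvex, hence uniformly Lipschitz. By Arzelà–Ascoli there is a minimizer $g$. Write $\phi,\psi,\theta$ for the associated functions.

As a Moreau envelope, $\psi$ is $C^{1,1}$, with $0\le D^2\psi\le\Lambda$. The minimum defining $\psi(z)$ is attained at $z'=z-\Lambda^{-1}D\psi(z)$, and
$$y\in\partial\phi(z')\iff D\psi(z'+\Lambda^{-1}y)=y.$$

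Where $\Lambda-H$ is singular, $\Lambda^{-1/2}H\Lambda^{-1/2}$ has the eigenvalue $1$, so (b) holds. Let $\mathcal G$ be the set where $D\psi$ is differentiable and $\Lambda-H$ is invertible. For $z\in\mathcal G$ we have $\partial\phi(z')=\{D\psi(z)\}$. Indeed, a segment in $\partial\phi(z')$ starting at $D\psi(z)$ with direction $\eta\ne0$ would give $H\Lambda^{-1}\eta=\eta$.

Let $\zeta\ge0$ be continuous and periodic, and let $s\downarrow0$. Then $\psi_{g+s\zeta}\le\psi$ everywhere. For $z\in\mathcal G$, the maximizers $y_s$ defining $\phi_{g+s\zeta}(z')$ converge to $D\psi(z)$, and
$$\psi(z)-\psi_{g+s\zeta}(z)\ge \phi(z')-\phi_{g+s\zeta}(z')\ge s\zeta(y_s).$$
Minimality and Fatou's lemma give $\int_{\mathcal G}f\,\zeta(D\psi)\le\int\zeta$. Thus $D\psi$ pushes $f1_{\mathcal G}\,dz$ forward to a measure dominated by Lebesgue measure. For compact $A\subset\mathcal G$, the area formula yields
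$$\int_Af\le|D\psi(A)|\le\int_A\det H.$$
So (a) holds a.e. in $\mathcal G$. $\square$

**Proposition 6.** *There is $q_0>3/2$ such that $\rho$ is bounded in $L^1(J;L^{q_0}(\Omega'))$ for every cylinder $Q'=J\times\Omega'\Subset Q$.*

*Proof.* For $\gamma>3/2$ this follows from (8). Assume $5/4<\gamma\le3/2$.

**Step 1: parameters.** We claim that there are $q\in(3/2,\gamma+1/4)$ and $\alpha>3/(4\gamma-3)$ with the following property. For
$$1\le R\le R_h:=\kappa^{-\alpha},\qquad L=R^{q-\gamma},\qquad U=R^{(q-1)/2},$$
one has
$$L\zeta_h+LU\sqrt h+(LU)^{2/\gamma-1}\sqrt\kappa\le C.\tag{18}$$

By continuity, it suffices to show that all powers of $h$ in (18) are strictly positive for $q=3/2$, $\alpha=3/(4\gamma-3)$ and $R=R_h$. In that case $L=\kappa^{-l_1}$ and $LU=\kappa^{-l_2}$, where
$$l_1=\frac{3(3-2\gamma)}{2(4\gamma-3)},\qquad l_2=\frac1{2\beta_*},\qquad 2l_1\le l_2<\frac34 .$$
By (4), $\beta l_2<1/2$ and $\beta l_1<1/4$. Also $l_1<1/2$ and $l_2(2/\gamma-1)<9/20$. The remaining condition is
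$$\beta(1+2\gamma l_1)<2\gamma-1.\tag{19}$$
It follows from (4) and the identity
$$2\gamma-1-\beta_*(1+2\gamma l_1)=\frac{(3-2\gamma)(6\gamma-5)}{3(7-4\gamma)}\ge0 .$$

**Step 2: the test function.** We shall prove
$$|\{\rho\ge R\}\cap Q'|\le CR^{-q}\qquad(1\le R\le R_h).\tag{20}$$
The energy bound gives $|\{\rho\ge R,\ |v|>U\}|\le CR^{-q}$, so we need only consider $|v|\le U$.

Fix $\chi\in C_c^\infty(Q;[0,1])$ equal to $1$ near $\overline{Q'}$, and put $\underline\rho=\min(\rho,\tilde\rho)$. On the second half of each time step, $\underline\rho\ge\rho/2$. It therefore suffices to bound the measure of
$$E_R=\{\rho\ge R,\ \underline\rho\ge R/2,\ |v|\le U,\ \chi=1\}.$$

Let $M\ge1$ be a constant to be fixed, and suppose that $E_R$ contains a set $E$ with $|E|=MR^{-q}$. The constants $c,C$ below do not depend on $M,R,h$. Since $L^4\le R$,
$$\varepsilon_0:=\frac{R^{\gamma-1}L^4|E|}{|\mathbb T^4|}=\frac{ML^3}{|\mathbb T^4|R}\le\frac{CM}{L}.$$
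Assume $R\ge R_0(M)$, so that $\varepsilon_0\le1$ and $L\ge4$. Apply Lemma 5 with
$$f=\frac{1+R^{\gamma-1}L^41_E}{1+\varepsilon_0},\qquad \Lambda=\operatorname{diag}(4LU^2,L,L,L).$$
Periodicity and $0\le H\le\Lambda$ give
$$|D\theta|\le C,\qquad|\nabla^2\theta|\le CL,\qquad|\nabla\partial_t\theta|\le CLU.\tag{21}$$

In case (a), $\operatorname{tr}H\ge4(1+\varepsilon_0)^{-1/4}\ge4-\varepsilon_0$. In case (b), $\operatorname{tr}H\ge L\ge4$. So the space-time Laplacian $\Delta_{t,x}\theta$ is at least $-\varepsilon_0$. It has mean zero, so its $L^1$ norm is at most $C\varepsilon_0$. Integrating by parts, we obtain the key bound
$$\int_{\mathbb T^4}\big(|\nabla^2\theta|^2+|\nabla\partial_t\theta|^2\big)=\int_{\mathbb T^4}\Delta_x\theta\;\Delta_{t,x}\theta\le CL\varepsilon_0\le CM.\tag{22}$$

**Step 3: an upper bound.** Define
$$A=\begin{pmatrix}\tilde\rho&\underline\rho v^{\mathsf T}\\ \underline\rho v&\rho v\otimes v+pI\end{pmatrix}.$$
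For $\xi=(\xi_0,\xi')$ it satisfies
$$A\xi\cdot\xi\ge\underline\rho(\xi_0+v\cdot\xi')^2+p|\xi'|^2.\tag{23}$$

Test (13) for $r=\rho$ with $\chi\partial_t\theta$, test (14) with $\chi\nabla\theta$, and add. These Lipschitz tests are admissible because all coefficients are bounded for fixed $h$. The terms containing $D\chi$ are bounded by (21), and $\|\operatorname{tr}A\|_1\le C$. Hence
$$\int\chi A:H\le C+\int\chi(S_h-e_m):\nabla^2\theta-\int\chi\big(e_\rho+\tilde m-m+2(\rho-\underline\rho)v\big)\cdot\nabla\partial_t\theta .$$

By Lemma 4, the last bracket is dominated by a term of size $C\sqrt h$ in $L^1$ plus a term of size $C\sqrt\kappa$ in $L^\gamma$. By (21) and (22),
$$\|\nabla\partial_t\theta\|_{\gamma/(\gamma-1)}\le C\sqrt M\,(LU)^{2/\gamma-1}.$$
Using (22) for the term with $S_h$, and (16), (18) and (21) for the errors, we find
$$\int\chi A:H\le C\sqrt M.\tag{24}$$

**Step 4: a lower bound.** We have $A:H\ge0$ a.e. We claim that $A:H\ge cR^\gamma L$ a.e. on $E$.

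In case (a), (23) gives $\det A\ge cR^{1+3\gamma}$. Therefore $A:H\ge4(\det A\det H)^{1/4}\ge cR^\gamma L$.

In case (b), $A:H\ge A\xi\cdot\xi$. If $|\xi'|^2\ge L/2$, the pressure term in (23) suffices. Otherwise $|\xi_0|\ge U\sqrt{2L}$ and $|v\cdot\xi'|\le U\sqrt{L/2}$, so $A\xi\cdot\xi\ge RU^2L/4\ge R^\gamma L/4$.

Since $R^\gamma L|E|=M$, (24) gives $cM\le C\sqrt M$. This is false for a large fixed $M$. Thus $|E_R|<MR^{-q}$ for $R_0(M)\le R\le R_h$, which proves (20).

**Step 5: very large densities.** By (20), $\min(\rho,R_h)$ is bounded in $L^{q_0}(Q')$ for every $q_0<q$. For $3/2<q_0<q$, (11) gives
$$\int_0^T\|\rho1_{\rho>R_h}\|_{L^{q_0}(\Omega')}\le R_h^{1-2\gamma/q_0}\int_0^T\|\rho\|_{L^{2\gamma}(\Omega')}^{2\gamma/q_0}\le C\kappa^{\alpha(2\gamma/q_0-1)-1}.$$
Since $\alpha>3/(4\gamma-3)$, this is bounded when $q_0$ is close to $3/2$. $\square$

## 5. The potential of the effective viscous flux

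From now on $\gamma>5/4$ is arbitrary. The letter $c$ denotes small positive exponents, and $\eta_s$ is an even spatial mollifier of radius $s$.

### 5.1. Preliminaries

By Proposition 6 and the energy bound, $m=\sqrt\rho\cdot\sqrt\rho\, v$ is locally bounded in $L^2L^{2q_0/(q_0+1)}$. Interpolating with $L^\infty L^1$, we find that $m$ and $\tilde m$ are locally bounded in
$$X=L^{s_1}L^{s_2}\qquad\text{for some } s_1>2,\ s_2>6/5.$$
After decreasing these exponents slightly, (15) gives $\tilde m-m\to0$ locally in $X$.

Fix $s_3\in(2,6)$ close to $6$ and $r\in(1,6/5)$ close to $1$, so that
$$\|fg\|_r\le C\|f\|_X\|g\|_{L^2L^{s_3}}.\tag{25}$$
We have $1+\beta<2\gamma$, by (19) if $\gamma\le3/2$ and trivially otherwise. Hence $\zeta_h\le Ch^c$. Inverse inequalities bound $\|e_m\|_\infty$ by a fixed negative power of $h$. After decreasing $r$, interpolation therefore gives $\|e_m\|_r'\to0$.

Call a bounded sequence $g_h$ in a space $Y$ *$x$-compact* if
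$$\lim_{s\to0}\limsup_{h\to0}\|g_h-g_h*\eta_s\|_Y=0.$$
By (5), $u_h$ and $v_h$ are $x$-compact in $L^2L^s$ for every $s<6$. We use the following form of [17, Lemma 5.1].

**Product rule.** *Let $Y$ be a reflexive mixed Lebesgue space, $f_h\rightharpoonup f$ in $Y$, and $g_h\rightharpoonup g$ in $Y'$. Suppose that $\partial_tf_h$ is bounded in $L^1+\operatorname{div}L^1$ and that $g_h$ is $x$-compact in $Y'$. Then $f_hg_h\to fg$ in distributions.*

Indeed, one may replace $g_h$ by $g_h*\eta_s$. For a test function $\varphi$, the sequence $(\varphi f_h)*\eta_s$ is bounded in $W^{1,1}(0,T;C^1)$, so it converges strongly in $Y$.

Next, for $k\geq1$ and a small $c_1>0$, set
$$b=\frac{T_k(\rho)}k\in[0,1],\qquad \delta=\sqrt\kappa\,h^{c_1},\qquad b^\delta=\tilde b*\eta_\delta .$$
We require $c_1<1-\beta/2$, so that $h/\delta\to0$.

**Lemma 7.** *If $c_1$ is small enough, then*
$$\partial_tb^\delta+\operatorname{div}(b^\delta v+e_k)=f_k,\qquad\|e_k\|_{X'}\le Ch^c,\quad\|f_k\|_1\le Ck^{-1/2},\tag{26}$$
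*uniformly in $k$. Moreover $\|b^\delta-b\|_2'\to0$.*

*Proof.* Mollify (13). The source is $f_k=(b^2\operatorname{div}_hu-k^{-1}\mathcal N_{T_k})*\eta_\delta$. Its bound follows from $b^2\le\sqrt{\rho/k}$ and (10). The flux error is
$$e_k=(bv+e_b)*\eta_\delta-b^\delta v.$$

The function $b$ is $1$-Lipschitz in $\sqrt\rho$. So (5), (9), (10) and (13) give $\|e_k\|_1\le C(\sqrt h+\sqrt\kappa)$.

All parts of $e_k$ are bounded in $L^2L^6$, except the one dominated by $C(d|[b]|)*\eta_\delta$. By Young's inequality, that part has norm at most $C\sqrt\kappa/\delta=Ch^{-c_1}$. Since $s_1'<2$ and $s_2'<6$, interpolation gives
$$\|e_k\|_{X'}\le C(\sqrt h+\sqrt\kappa)^{\vartheta}h^{-c_1},$$
with $\vartheta>0$ independent of $c_1$. This proves (26) for small $c_1$.

Finally, (6), (9) and (10) give $\|b^\delta-b\|_2'\le C(\sqrt h+\delta/\sqrt\kappa)$. $\square$

### 5.2. The pressure estimate

Let $\mathcal R=\nabla^2\Delta^{-1}$ on $\mathbb T^3$. For $\chi\in C_c^\infty(Q;[0,1])$ define the potential
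$$\omega_h=\Delta^{-1}\operatorname{div}(\chi\tilde m).$$
It has compact support in time. Its gradient $\nabla\omega_h=\mathcal R(\chi\tilde m)$ is bounded in $X$, so $v\cdot\nabla\omega_h$ is bounded in $L^r$. By (14),
$$\partial_t\omega_h=-\mathcal R:(\chi\Sigma)+\Delta^{-1}\operatorname{div}(\Sigma\nabla\chi+\tilde m\,\partial_t\chi).\tag{27}$$

The tensor $\Sigma-pI$ is locally bounded in $L^r$, and $p$ is bounded in $L^\infty L^1$. Also $\Delta^{-1}\operatorname{div}$ maps $L^1(\mathbb T^3)$ to $L^r(\mathbb T^3)$. Hence
$$\partial_t\omega_h=-\chi p+\Theta_h,\qquad\|\Theta_h\|_r\le C.\tag{28}$$

**Proposition 8.** *The pressure is bounded in $L^{s}_{\rm loc}(Q)$ for some $s>1$.*

*Proof.* Take $\chi=1$ near $\overline{Q'}$, where $Q'\Subset Q$. Let $\pi_N(z)=\max(-N,\min(z,N))$. Test (26) with $\pi_N(\omega_h)$. Using (28) and $\|b^\delta\|_{r'}\le Ck^{-1/r'}$, we get
$$\int_{|\omega_h|<N}\chi p\,b^\delta\le C\big(Nk^{-1/2}+k^{-1/r'}+h^c\big).$$
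On the other hand, $\int\partial_t(\omega_h-\pi_N(\omega_h))=0$. Therefore
$$\int_{|\omega_h|\ge N}\chi p=\int_{|\omega_h|\ge N}\Theta_h\le CN^{-1/r'}.$$
With $N=k^{1/4}$, these bounds give $\int\chi p\,b^\delta\le C(k^{-c}+h^c)$.

By (6) and (10) applied to $\rho^{\gamma/2}$, we have $\|(\chi p)*\eta_\delta-\chi p\|_1\le C\delta/\sqrt\kappa=Ch^{c_1}$. So we may replace $b^\delta$ by $\tilde b$. Where $\rho\ge k$, the mean of $\tilde b$ over the time step is at least $1/4$. Thus
$$\int_{Q'\cap\{\rho\ge k\}}p\le C(k^{-c}+h^c).$$
The left side vanishes unless $k\le\|\rho\|_\infty\le Ch^{-3}$. It is therefore at most $Ck^{-c/3}$ for all $k\geq1$, which proves the claim. $\square$

We decrease $r$ so that $p$ is locally bounded in $L^r$. Then $\omega_h$ is bounded in $W^{1,r}((0,T)\times\mathbb T^3)$.

### 5.3. The effective viscous flux identity

We now restore the index $h$ and pass to a subsequence. Let $\rho,u$ be the weak limits of $\rho_h,u_h$, and let bars denote other weak limits, for all $k\in\mathbb N$. By (5), $v_h\rightharpoonup u$ and $\nabla_hu_h\rightharpoonup\nabla u$. Since $u$ vanishes outside the Lipschitz domain $\Omega$, it lies in $L^2H^1_0(\Omega)$.

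**Proposition 9.** *For every $k\in\mathbb N$, almost everywhere in $Q$,*
$$\overline{pT_k}-\overline p\;\overline{T_k}=\nu\big(\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u\big).\tag{29}$$

*Proof.* Fix $k$ and $\chi$, and pass to further subsequences as needed. Let $\bar b$ be the weak limit of $b^\delta$. It equals $\overline{T_k}/k$ in $Q$. Put
$$W_h=\partial_t\omega_h+v_h\cdot\nabla\omega_h.$$

**Step 1: $(b^\delta-\bar b)W_h\to0$ in distributions.** By Rellich's theorem, $\omega_h\to\omega$ in $L^1$. Put $\Psi_h=\omega_h-\omega$ and test (26) with $\varphi\,\pi_N(\Psi_h)$, where $\varphi\in C_c^\infty(Q)$.

The terms in which $\pi_N(\Psi_h)$ is not differentiated are $O(N)$. This includes the term with $f_k$, which contains the numerical dissipation. The term with $e_k\cdot\nabla\Psi_h$ is $O(h^c)$. Hence
$$\Big|\int_{|\Psi_h|<N}\varphi\, b^\delta(\partial_t+v_h\cdot\nabla)\Psi_h\Big|\le C(N+h^c).$$
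The integrand is bounded in $L^r$, and $|\{|\Psi_h|\ge N\}|\to0$ for fixed $N$. Letting $h\to0$ and then $N\to0$, we obtain
$$b^\delta(\partial_t+v_h\cdot\nabla)\Psi_h\to0\quad\text{in distributions.}$$

The product rule gives $b^\delta v_h\rightharpoonup\bar bu$ in $L^2L^6$, and $v_h\cdot\nabla\omega_h\rightharpoonup u\cdot\nabla\omega$ in $L^r$. So $b^\delta W_h$ and $\bar bW_h$ both converge to $\bar b(\partial_t\omega+u\cdot\nabla\omega)$.

**Step 2: the structure of $W_h$.** Since $\mathcal R:\nabla(\chi u_h)=\operatorname{div}(\chi u_h)$, estimate (5) gives
$$\mathcal R:(\chi\nabla_hu_h)=\chi\operatorname{div}_hu_h+\ell_h+j_h,\qquad \ell_h=u_h\cdot\nabla\chi-\mathcal R:(u_h\otimes\nabla\chi),$$
where $\|j_h\|_2\le C$ and $\|j_h\|_{L^2H^{-1}}\le Ch$. Inserting this in (27), we get
$$W_h=\chi(\nu\operatorname{div}_hu_h-p_h)+\mu j_h+Z_h.\tag{30}$$
The remainder $Z_h$ is $x$-compact in $L^r$, because it is the sum of the following terms.

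* Spatial means, the term $\mu\ell_h$, and the last term of (27). That last term is bounded in $L^rW^{1,r}$.
* The term $v_h\cdot\mathcal R(\chi(\tilde m_h-m_h))-\mathcal R:(\chi e_m)$, which tends to zero in $L^r$.
* The commutator $v_h\cdot\mathcal R(\chi m_h)-\mathcal R:(\chi m_h\otimes v_h)$.

For the commutator, (25) lets us replace $v_h$ by $v_h*\eta_s$ with an error that is small in $L^r$. The result is bounded in $L^rW^{1,s_2}$ by Calderón's estimate $\|\phi\mathcal Rf-\mathcal R(\phi f)\|_{W^{1,s_2}}\le C\|\phi\|_{C^1}\|f\|_{L^{s_2}}$.

**Step 3: conclusion.** The product rule gives $(b^\delta-\bar b)Z_h\to0$ in distributions. Also $j_h\rightharpoonup0$ in $L^2$, and $|\int\varphi b^\delta j_h|\le Ch/\delta\to0$. By Step 1 and (30),
$$(b^\delta-\bar b)\,\chi\,(\nu\operatorname{div}_hu_h-p_h)\to0\quad\text{in distributions.}$$
Lemma 7 and Proposition 8 allow us to replace $b^\delta$ by $T_k(\rho_h)/k$. Since $\chi$ is arbitrary, (29) follows. $\square$

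## 6. Proof of Theorem 1

We follow Feireisl's oscillation argument [4], in the centred form used in [18], and keep track of the numerical dissipation.

**Step 1: oscillations.** At each point of $Q$, let $Y,Y'$ be independent random variables whose law is the Young measure of $(\rho_h)$. Then $\rho=\mathbb EY$, and $\overline{T_k}=\mathbb ET_k(Y)$ increases to $\rho$.

Let $\Gamma_k$ be the common value in (29). Proposition 8 lets us compute it from the Young measure. Since $T_k$ is increasing and $1$-Lipschitz,
$$\Gamma_k=\frac a2\mathbb E\big[(Y^\gamma-Y'^\gamma)(T_k(Y)-T_k(Y'))\big]\ge\frac a2\,\mathbb E|T_k(Y)-\overline{T_k}|^{\gamma+1}\ge0 .$$
The right side of (29) gives
$$\int_Q\Gamma_k\le C\Big(\int_Q\mathbb E|T_k(Y)-\overline{T_k}|^2\Big)^{1/2}.$$
Because $\gamma+1>2$, these inequalities and Fatou's lemma yield
$$\sup_k\int_Q\mathbb E|T_k(Y)-\overline{T_k}|^{\gamma+1}\le C,\qquad \int_Q\mathbb E|Y-\rho|^{\gamma+1}\le C.\tag{31}$$
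Since $|T_k(\rho)-\overline{T_k}|\le\mathbb E|Y-\rho|$, dominated convergence gives
$$T_k(\rho)-\overline{T_k}\to0\quad\text{in }L^2(Q)\text{ as }k\to\infty.\tag{32}$$

**Step 2: the limit is renormalized.** Let $b\in C^1[0,\infty)$ with $b'=0$ on $[M,\infty)$. Take (13) with $B=T_k$. Its flux error tends to zero in $L^1$, and $T_k(\rho_h)v_h\rightharpoonup\overline{T_k}u$ by (9) and the product rule.

Convolve this equation with $\eta_s$ and apply the chain rule for $b$. Let $h\to0$; the mollified functions converge strongly. Then let $s\to0$, using the DiPerna–Lions lemma [3]: for bounded $f$ and $u\in L^2H^1$,
$$\operatorname{div}(fu)*\eta_s-\operatorname{div}((f*\eta_s)u)\to0\quad\text{in }L^1.$$
By (10), the pair $(\overline{T_k},u)$ satisfies (1), with datum $b(T_k(\rho_0))$ and test function $\varphi$, up to an error of at most
$$C_{b,\varphi}\Big(k^{1-\gamma_0}+\int_{\{\overline{T_k}\le M\}}\big|\overline{k^{-1}T_k^2\operatorname{div}u}\big|\Big).$$

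Now $k^{-2}T_k^4\le k^{1-\gamma_0}T_k^{1+\gamma_0}$. By Cauchy–Schwarz and (31), the last integral is at most
$$C\Big(k^{1-\gamma_0}\int_{\{\overline{T_k}\le M\}}\mathbb E\,T_k(Y)^{1+\gamma_0}\Big)^{1/2}\le C_Mk^{(1-\gamma_0)/2}.$$
Letting $k\to\infty$ proves (1) for this $b$.

The function $L_k$ is bounded and monotone, and $\rho L_k'$ is bounded and tends to $0$ as $\rho\to0$. Cutting off $L_k'$ near $0$ and $\infty$, and using dominated convergence, we obtain (1) for $b=L_k$ as well.

**Step 3: strong convergence by convexity.** Integrate (7) with $B=L_k$, drop $\mathcal N_{L_k}\ge0$, and let $h\to0$. Subtract the integral of (1) with $b=L_k$. For a.e. $t$,
$$\int\big(\overline{L_k}-L_k(\rho)\big)(t)\le\int_0^t\!\!\int\big(T_k(\rho)\operatorname{div}u-\overline{T_k\operatorname{div}u}\big)\le\int_0^t\!\!\int\big(T_k(\rho)-\overline{T_k}\big)\operatorname{div}u .$$
The second inequality uses $\Gamma_k\ge0$. By (32), the right side tends to zero as $k\to\infty$.

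Both $L_1$ and $L_k-L_1$ are convex, so
$$0\le\overline{L_1}-L_1(\rho)\le\overline{L_k}-L_k(\rho).$$
Hence $\overline{L_1}=L_1(\rho)$. As $L_1$ is strictly convex, the Young measure is a Dirac mass. Thus $\rho_h\to\rho$ in $L^1(Q)$ and, by Proposition 8, in $L^\gamma_{\rm loc}(Q)$.

**Step 4: the limit equations.** By (15) and interpolation, $\tilde\rho_h-\rho_h\to0$ in $L^2L^{5/4}$. The product rule in this space gives $m_h\rightharpoonup\rho u$. Since $\|e_\rho\|_1\to0$, the continuity equation follows from (13).

The product rule in $X$, applied to $\chi\tilde m_h$ and $v_h$, gives $m_h\otimes v_h\rightharpoonup\rho u\otimes u$ locally in $Q$. Since $\|e_m\|_1'\to0$, we can pass to the limit in (14). Test functions that do not vanish at $t=0$ are allowed, because $m_h\otimes v_h$ and $p_h$ are bounded in $L^\infty L^1$. The energy inequality follows from (8) by weak lower semicontinuity. So $(\rho,u)$ is a weak solution.

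Finally, $\sqrt{\rho_h}v_h\rightharpoonup\sqrt\rho\,u$ in $L^2$, and $\rho_h|v_h|^2\rightharpoonup\rho|u|^2$ locally. Hence $\sqrt{\rho_h}v_h$ converges strongly in $L^2_{\rm loc}(Q)$. Since $m_h$ is bounded in $L^\infty L^{2\gamma/(\gamma+1)}$, it follows that $m_h\to\rho u$ in $L^1(Q)$. $\blacksquare$
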